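# Invariance principles with a stationary remainder

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Komlós–Major–Tusnády theorems and their extensions to dependent sequences approximate partial sums by a Wiener process with an error $O(\log n)$ or $o(n^{1/p})$. As almost sure bounds these are best possible. We show that the error at a given time need not grow at all. A weakly dependent stationary sequence can be written as $Y_k=\sigma Z_k+D_k-D_{k-1}$, where the $Z_k$ are i.i.d. normal and $(Y_k,Z_k,D_k)$ is stationary. Thus $S_n-\sigma W(n)$ is bounded in probability. We give a necessary and sufficient condition for such a decomposition with polynomially decaying tails of $D_0$, and verify it for weakly $\mathcal M$-dependent sequences, strongly mixing sequences and Gibbs measures. For i.i.d. sequences $EY_0^2\log^+|Y_0|<\infty$ is sufficient, and it is necessary up to an iterated logarithm. Finally we prove an analogue of Ornstein's theorem for partial sums: for nonarithmetic functionals of absolutely regular sequences, entropy and variance are complete invariants up to isomorphism and coboundaries.

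## 1. Introduction

Consider a random walk $S_n=Y_1+\dots+Y_n$ with centered steps of unit variance. By the theorems of Komlós, Major and Tusnády [12], it can be constructed together with a Wiener process $W$ so that
$$S_n-W(n)=O(\log n)\quad\text{or}\quad S_n-W(n)=o(n^{1/p})\qquad\text{a.s.},\tag{1}$$
according as the steps have an exponential moment or a moment of order $p>2$. Neither bound can be improved. In particular, an error $o(\log n)$ forces the steps to be normal (Bártfai [2]).

Much work has gone into proving (1) under dependence. Wu [26] and Liu and Lin [13] treated $p\le4$. Berkes, Hörmann and Schauer [4] came close to $n^{1/p}$ for all $p>2$, using a perturbed time scale and a second Wiener process. Berkes, Liu and Wu [5] then obtained $o(n^{1/p})$ with one Wiener process for functions of i.i.d. sequences. For strongly mixing sequences, Markov chains and dynamical systems see [15], [16] and [8].

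The lower bounds behind (1) come from rare events, such as a very large step or a very long run. They do not say that $S_n-W(n)$ must be large at a typical time. The purpose of this paper is to show that it need not be. By a *white noise* we mean an i.i.d. standard normal sequence $\{Z_k\}$, and we write $W(n)=Z_1+\dots+Z_n$.

**Definition 1.** A stationary sequence $\{Y_k,k\in\mathbb Z\}$ satisfies the *stationary invariance principle* (SIP) with variance $\sigma^2>0$ if it can be redefined together with a white noise $\{Z_k\}$ and real random variables $D_k$ so that $\{(Y_k,Z_k,D_k)\}$ is stationary and
$$Y_k=\sigma Z_k+D_k-D_{k-1}.\tag{2}$$

Summing (2) gives
$$S_n=\sigma W(n)+D_n-D_0=\sigma W(n)+O_P(1).\tag{3}$$
There is one Wiener process and no time change, and the same bound holds for every increment, whatever its length and position. Relation (2) has the form of Gordin's decomposition [11], with the martingale differences replaced by independent normal variables. For each separate $n$ it is known, under stronger moment assumptions, that $S_n$ can be coupled with a normal variable at bounded mean distance [9, 19]. Those couplings change with $n$. To our knowledge (3) is new even for the simple random walk.

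Our main theorem characterizes the sequences satisfying (2) with $E|D_0|^r<\infty$ for some $r>0$. The condition is that block sums of length $n$ can be approximated by independent normal variables with an error $n^{1/2-a}$, for some $a>0$. A crude blocking argument gives this, so such an argument already implies a remainder bounded in probability. One class to which this applies is the following, introduced in [4].

**Definition 2.** The sequence $\{Y_k\}$ is *weakly $\mathcal M$-dependent in $L^p$ with rate $\delta(\cdot)$* if there are variables $Y_k^{(m)}\in L^p$ with $\|Y_k-Y_k^{(m)}\|_p\le\delta(m)$ and the following property. If $I_1,\dots,I_r$ are intervals and the distance of $I_i$ and $I_j$ exceeds $\max(m_i,m_j)$ for $i\neq j$, then the vectors $\{Y_k^{(m_i)},k\in I_i\}$ are independent.

The proof descends through dyadic scales, as in [12]. In place of quantile transforms, which leave an error at every scale, we make rounded positions of the two processes agree exactly outside sets of summable density. The conditional laws involved are controlled by entropy, in the manner of Ornstein [18] and Marton [14]. The passage from tight sums to coboundaries goes back to Schmidt [23]. For i.i.d. sequences we use Lindeberg's method with Gaussian smoothing, as in [9], but on the space of paths. The isomorphism theorem uses the category method of Burton and Rothstein [7, 22].

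Section 2 states the results and Section 3 gives examples. Section 4 contains an application to increments. The main theorems are proved in Section 5.

## 2. Main theorems

The notation $a_n\ll b_n$ means $a_n=O(b_n)$.

**Theorem 1.** *Let $\{Y_k\}$ be stationary and $\sigma>0$. The following are equivalent.*

(a) *There are $q,a,C>0$ such that for each $n=1,2,4,8,\dots$ the sequence can be redefined together with a white noise $\{Z_i^{(n)}\}$ satisfying*
$$\sup_{i\ge1}E\left|\frac{S_{in}-S_{(i-1)n}}{\sqrt n}-\sigma Z_i^{(n)}\right|^q\le Cn^{-a}.\tag{4}$$

(b) *The SIP holds with variance $\sigma^2$, and $E|D_0|^r<\infty$ for some $r>0$.*

No mixing condition is assumed, and the couplings in (a) for different $n$ need not be related.

**Theorem 2.** *Let $\{Y_k\}$ be centered, stationary and weakly $\mathcal M$-dependent in $L^p$, where $p>2$ and $\delta(m)\ll m^{-A}$ with $A>1/2$. Then $\sigma^2=\lim ES_n^2/n$ exists. If $\sigma>0$, then* (a) *and* (b) *hold.*

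The bound on $A$ is sharp; see Section 3.1. The approximation in [4] requires $A>1$, and its error approaches $n^{1/p}$ only as $A\to\infty$.

Relations (1) and (3) measure different things, and we do not claim the rates (1) for our stationary coupling. On a finite horizon, however, a tight remainder can be added to any uniform approximation at little cost.

**Proposition 1.** *Assume* (a), *and assume that there are couplings with $\max_{n\le N}|S_n-\sigma W(n)|=O_P(N^\varrho)$, where $0<\varrho<1/2$. Then for every $\varepsilon>0$ there are couplings, one for each $N$, with*
$$\max_{n\le N}|S_n-\sigma W(n)|=O_P(N^{\varrho+\varepsilon})\quad\text{and}\quad S_\tau-\sigma W(\tau)=O_P(1),$$
*where $\tau$ is an independent uniform element of $\{1,\dots,N\}$.*

For independent variables more precise results hold.

**Theorem 3.** *Let $\{Y_k\}$ be i.i.d. with mean 0 and variance 1.*

(i) *If $EY_0^2\log^+|Y_0|<\infty$, then the SIP holds.*

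(ii) *If $S_n-W(n)=O_P(1)$ under some coupling, then $E[Y_0^2\log|Y_0|/\log\log|Y_0|;\,|Y_0|>16]<\infty$.*

(iii) *If $E|Y_0|^{2+r}<\infty$ with $0<r<1$, then the SIP holds with $E|D_0|^r<\infty$.*

(iv) *If $EY_0^4<\infty$, then the SIP holds with $E|D_0|<\infty$ if and only if $EY_0^3=0$.*

For example, the simple random walk has a coupling with $\sup_nE|S_n-W(n)|<\infty$. Part (iv) also shows that one cannot take $r=1$ in Theorem 1. We do not know whether the iterated logarithm in (ii) can be removed.

We next ask whether the probability space has to be enlarged. Let $\xi=\{\xi_k\}$ be the coordinate process on $\Omega=[0,1]^{\mathbb Z}$ under a measure $\mu$ invariant for the shift $T$. Any Polish state space can be coded in this way. Let $Y_k=f(T^k\xi)$.

**Assumption 1.**

(A) The sequence $\xi$ is absolutely regular, that is, its $\beta$-mixing coefficients $\beta(m)$ tend to 0.

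(B) We have $EY_0=0$ and $ES_n^2\ll n$, and the numbers $\theta(m)=E|Y_0-E(Y_0\mid\xi_{-m},\dots,\xi_m)|$ are summable.

(C) The sequence $\{Y_k\}$ satisfies the SIP with variance $\sigma^2>0$.

(D) The function $f$ is *nonarithmetic* in the following sense. Obtain $\xi^*$ from $\xi$ by redrawing $\xi_{-r},\dots,\xi_r$ from their conditional law given the other coordinates. Put $\Psi^{(r)}=\sum_k(f(T^k\xi)-f(T^k\xi^*))$, which converges in $L^1$ by (B). Then there is no $s>0$ such that $\Psi^{(r)}\in s\mathbb Z$ a.s. for all $r\ge0$.

In applications, (C) is supplied by Theorems 1–3.

**Theorem 4.** *Let $(\Omega,\mu,T,f)$ and $(\Omega',\mu',T',f')$ satisfy Assumption 1. There exist an isomorphism $\Phi$ of the two measure preserving systems and a measurable function $g$ with*
$$f=f'\circ\Phi+g-g\circ T^{-1}\quad\text{a.s.}\tag{5}$$
*if and only if $\sigma=\sigma'$ and the systems have the same entropy, finite or infinite.*

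Without (5) this is Ornstein's theorem. The closest earlier results known to us are those of Rudolph [21] on compact extensions of Bernoulli shifts, and of Aaronson and Keane [1], who compare random walks as infinite measure preserving transformations. Taking for the second system a white noise multiplied by $\sigma$, we get the following.

**Corollary 1.** *Let Assumption 1 hold and let the entropy be infinite, as it is when the $\xi_k$ are i.i.d. without atoms. Then there are measurable functions $z,g$ such that $Z_k=z(T^k\xi)$ is a white noise generating the same $\sigma$-field as $\xi$, and* (2) *holds with $D_k=g(T^k\xi)$.*

## 3. Examples of processes with a stationary remainder

Condition (a) is usually checked through the next criterion, proved in Section 5.3.

**Proposition 2.** *Let $\{Y_k\}$ be centered and stationary, with $\|S_n\|_p\le n^{1/2+o(1)}$ for some $p>2$. Suppose that for some $a>0$ and every $n$ there are, on an extension of the probability space, independent variables $\eta_i$ with*
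$$\sup_iE|S_{in}-S_{(i-1)n}-\eta_i|\ll n^{1/2-a}.\tag{6}$$
*Then $\sigma^2=\lim ES_n^2/n$ exists. If $\sigma>0$, then* (a) *and* (b) *hold.*

In applying it below we assume $\sigma>0$.

### 3.1. Time series

Theorem 2 applies to the linear, nonlinear and augmented GARCH models shown in [4, Section 3] to be weakly $\mathcal M$-dependent, whenever $p>2$ and $A>1/2$.

It fails for $A=1/2$. Let $Y_k=\sum_{j\ge1}j^{-1}\varepsilon_{k-j}$, where $\{\varepsilon_k\}$ is a white noise. Truncating the series gives $\delta(m)\ll m^{-1/2}$ in every $L^p$. But $S_n$ is normal with $ES_n^2/n\to\infty$, which excludes (3).

If $\xi$ is i.i.d., $EY_0=0$ and $\|Y_0-E(Y_0\mid\xi_{-m},\dots,\xi_m)\|_p\ll m^{-A}$ with $p>2$ and $A>1$, then (A)–(C) hold. Condition (D) holds whenever $\Psi^{(0)}$ is not concentrated on a lattice. For a linear process $\sum a_j\varepsilon_{k-j}$ with $\sum|a_j|<\infty$ we have $\Psi^{(0)}=(\varepsilon_0-\varepsilon_0^*)\sum a_j$.

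### 3.2. Strongly mixing processes

Let $\{Y_k\}$ be centered and stationary, with $E|Y_0|^s<\infty$ for some $s>2$. Suppose that its strong mixing coefficients satisfy $\alpha(m)\ll m^{-A}$ with $A>s/(s-2)$. Yokoyama's inequality [25] gives $\|S_n\|_p\ll\sqrt n$ for some $p>2$.

Delete the last $m=\lceil\sqrt n\,\rceil$ terms of each block, and call the remaining sums $X_i$. Successive conditional quantile transforms (see [20, Chapter 5]) give independent $\eta_i$ with
$$E|X_i-\eta_i|\le\int\min\{4\alpha(m),2P(|X_i|\ge|x|)\}\,dx\ll\sqrt{n\alpha(m)}.$$
Hence (6) holds, and so does the SIP.

### 3.3. Ergodic sums

Let $\mu$ be the Gibbs measure of a Hölder potential on a mixing subshift of finite type, and let $f$ be centered and Hölder continuous. By symbolic coding this includes mixing Anosov diffeomorphisms [6]. Here $\beta(m)$ and $\theta(m)$ decay exponentially. Gordin's decomposition has bounded terms, so $\|S_n\|_4\ll\sqrt n$.

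Put $m=\lceil n^{1/4}\rceil$, replace $Y_k$ by $E(Y_k\mid\xi_{k-m},\dots,\xi_{k+m})$, and delete the last $3m$ terms of each block. Berbee's coupling lemma [3] then gives (6). Thus (A)–(C) hold.

Condition (D) holds if the numbers $S_n(y)-S_n(x)$, taken over all $n$ and all points $x,y$ of period $n$, lie in no lattice $s\mathbb Z$. Indeed, suppose that (D) fails. By continuity and the Gibbs property, $\sum_k(f(T^ku)-f(T^kx))\in s\mathbb Z$ whenever $u$ and $x$ differ in finitely many places. Let $u$ follow $y$ for $j$ periods and follow $x$ elsewhere, apart from two fixed connecting words. The sums for $j+1$ and $j$ differ by $S_n(y)-S_n(x)+o(1)$. Hence $S_n(y)-S_n(x)\in s\mathbb Z$.

## 4. Increments of partial sums

An error bound $n^{1/p}$ gives no information on typical increments over windows shorter than $n^{2/p}$. Under the SIP all windows are approximated at once. Put
$$R(k,\ell)=S_{k+\ell}-S_k-\sigma\bigl(W(k+\ell)-W(k)\bigr).$$

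**Proposition 3.** *Under* (2) *we have $P(|R(k,\ell)|>x)\le2P(|D_0|>x/2)$ for all $k,\ell$, and*
$$\lim_{x\to\infty}\limsup_{n\to\infty}\max_{\ell\le n}\frac1n\#\{1\le k\le n-\ell:|R(k,\ell)|>x\}=0\quad\text{a.s.}$$
*If also $E|D_0|^r<\infty$ and $\|S_n\|_p\le n^{1/2+o(1)}$ for some $r>0$ and $p>2$, then the same coupling satisfies $S_n-\sigma W(n)=O(n^{1/2-c})$ a.s. for some $c>0$.*

*Proof.* Since $R(k,\ell)=D_{k+\ell}-D_k$, the first two claims follow from stationarity and the ergodic theorem.

For the last, take $n_i=i^\kappa$ with an integer $\kappa>4/r$. By the Borel–Cantelli lemma, $D_{n_i}=O(n_i^{1/4})$ a.s. We have $n_{i+1}-n_i\ll n_i/i$. By Móricz's maximal inequality [17], the probability that $S$ or $W$ oscillates by more than $n_i^{1/2-c}$ on $[n_i,n_{i+1}]$ is at most $i^{-p/2}n_i^{cp+o(1)}$. This is summable for small $c$. ∎

## 5. Proof of the main theorems

We write $\mathcal L(X\mid\cdot)$ for conditional laws and $\|\mu-\nu\|=\sup_B|\mu(B)-\nu(B)|$. Shannon entropy is denoted by $H$ and mutual information by $\mathbf I$. Pinsker's inequality gives
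$$E\|\mathcal L(X\mid X',X'')-\mathcal L(X\mid X'')\|\le\mathbf I(X;X'\mid X'')^{1/2}.$$
If $U$ is uniform on $[0,1)$ and $0<q\le1$, then
$$E\bigl|\lfloor x+U\rfloor-\lfloor y+U\rfloor\bigr|^q\le|x-y|^q,\tag{7}$$
by Jensen's inequality, since equality holds for $q=1$. Probability spaces are enlarged whenever necessary. Constants $C,c>0$ may change from line to line.

### 5.1. Coupling lemmas

**Lemma 1.** *If $X$ is integer valued, $P(X\ne0)\le\beta$ and $E|X|^q\le R$, then $H(X)\le C_q\sqrt\beta\log(2+R)$.*

*Proof.* Let $u=P(X\neq0)>0$. Comparison with the law proportional to $k^{-2}$ and Jensen's inequality give
$$H(X\mid X\ne0)\le C+2E(\log|X|\mid X\ne0)\le C+(2/q)\log(R/u).$$
Multiply by $u$ and add the entropy of the event $\{X\ne0\}$, which is at most $C\sqrt u$. ∎

The next lemma is the main tool. It says that, given all the rounded positions of a walk, most of its finer details can be generated by a local rule. The rule is unaffected by rare perturbations of the walk, even if they depend on its whole future. For a law $\nu$ on $\mathcal Z\times\mathbb R$, with $\mathcal Z$ Polish, let $\nu_t$ be its translate by $t$ in the second coordinate.

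**Lemma 2.** *Given $\nu$ and $M>0$, there is a measurable map $\Gamma:\mathbb Z^2\times[0,1]\to\mathcal Z\times\mathbb R$ with the following property. Let $Q_0$ be a real random variable. For $1\le i\le n$ let $V_i=(\zeta_i,X_i)$ be random elements of $\mathcal Z\times\mathbb R$, and let $e_i$ be integer valued random variables. For some $\gamma>0$ put*
$$Q_i=Q_{i-1}+X_i+\gamma e_i,\qquad O_i=\lfloor Q_i/M\rfloor.$$
*Suppose that $0<q\le1$ and that, for all $i$ and all $0\le t\le M$,*
$$E\|\mathcal L(V_i\mid Q_0,V_1,\dots,V_{i-1})-\nu\|\le\varepsilon,\qquad\|\nu_t-\nu\|\le\varepsilon,\tag{8}$$
$$E|e_i|^q\le\varepsilon,\qquad E|(Q_i-Q_{i-1})/M|^q\le R.\tag{9}$$
*Then there are i.i.d. uniform variables $\omega_1,\dots,\omega_n$, independent of $(Q_0,O_1,\dots,O_n)$, such that*
$$\frac1n\sum_{i=1}^nP\bigl((\zeta_i,Q_i)\ne\Gamma(O_{i-1},O_i,\omega_i)\bigr)\le C_q\,\varepsilon^{1/16}\log(2+R).\tag{10}$$

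*Proof.* We may assume $\varepsilon\le1$. Put $B_0=Q_0$, $B_i=(\zeta_i,Q_i-MO_{i-1})$ and $B_{<i}=(B_0,\dots,B_{i-1})$. Then $A_i=O_i-O_{i-1}$ is a function of $B_i$. Write $A=(A_1,\dots,A_n)$ and $e=(e_1,\dots,e_n)$.

*Step 1: conditioning on the past.* By the chain rule and Lemma 1,
$$\sum_i\mathbf I(V_i;e\mid Q_0,V_1,\dots,V_{i-1})\le H(e)\le Cn\sqrt\varepsilon.$$
Let $\mathcal F_i=\sigma(Q_0,e,V_1,\dots,V_{i-1})$. By Pinsker's inequality and (8), the average over $i$ of $E\|\mathcal L(V_i\mid\mathcal F_i)-\nu\|$ is at most $C\varepsilon^{1/4}$.

Now $B_i$ is the translate of $V_i$ by $\gamma e_i+Q_{i-1}-MO_{i-1}$. This number is $\mathcal F_i$-measurable, and it lies in $[0,M)$ when $e_i=0$. As $B_{<i}$ is $\mathcal F_i$-measurable, the numbers $\beta_i=E\|\mathcal L(B_i\mid B_{<i})-\nu\|$ satisfy
$$\frac1n\sum_i\beta_i\le C\varepsilon^{1/4}.\tag{11}$$

*Step 2: conditioning on all rounded positions.* By maximal coupling there is a copy $A_i^*$ of $A_i$, independent of $B_{<i}$, with $P(A_i\ne A_i^*)\le2\beta_i$. Since $E|A_i|^q\le R+1$, Lemma 1 gives
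$$\mathbf I(A_i;B_{<i})\le\mathbf I(A_i;B_{<i}\mid A_i^*)\le H(A_i-A_i^*)\le C\sqrt{\beta_i}\log(2+R).$$
The entropy of $A$ is finite, and
$$\mathbf I(B_i;A\mid B_{<i},A_i)=H(A\mid B_{<i})-H(A\mid B_{<i+1})-H(A_i\mid B_{<i}).$$
The first two terms telescope. Since $H(A\mid B_0)\le\sum H(A_i)$, we obtain
$$\sum_i\mathbf I(B_i;A\mid B_{<i},A_i)\le\sum_i\mathbf I(A_i;B_{<i})\le Cn\varepsilon^{1/8}\log(2+R).\tag{12}$$

Let $\nu^k$ be $\nu$ conditioned on the strip $\mathcal Z\times[kM,(k+1)M)$, or any law on that strip if it is $\nu$-null. If another law $\pi$ gives the strips masses $\pi_k$ and conditional laws $\pi^k$, then
$$\sum_k\pi_k\|\pi^k-\nu^k\|=\Bigl\|\pi-\sum_k\pi_k\nu^k\Bigr\|\le2\|\pi-\nu\|.$$
Hence $E\|\mathcal L(B_i\mid B_{<i},A_i)-\nu^{A_i}\|\le2\beta_i$. Together with (11), (12) and Pinsker's inequality, this yields
$$\frac1n\sum_iE\|\mathcal L(B_i\mid B_{<i},A)-\nu^{A_i}\|\le C\varepsilon^{1/16}\log(2+R).\tag{13}$$

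*Step 3: the coupling.* Given $(B_0,A)$, generate pairs $(B_i,B_i^*)$ successively, each from a maximal coupling of the two laws in (13). The $B_i$ have their correct joint law. Given $(B_0,A)$, the $B_i^*$ are independent with laws $\nu^{A_i}$.

Choose maps $g(k,\cdot)$ carrying the uniform law to $\nu^k$. We can then write $B_i^*=g(A_i,\omega_i)$, with $\omega_i$ as in the statement. Let $\Gamma(u,v,\omega)$ be the translate of $g(v-u,\omega)$ by $Mu$. Now (13) gives (10). ∎

Let $f,f'$ be measurable functions on stationary sequence spaces $(\Omega,\mu,T)$ and $(\Omega',\mu',T')$. A *link* of $f$ and $f'$ is a probability on $\Omega\times\Omega'\times\mathbb R$ whose first two marginals are $\mu,\mu'$ and which is invariant under
$$\widehat T(x,x',d)=(Tx,\,T'x',\,d+f(Tx)-f'(T'x')).$$
The SIP says exactly that $Y_0$ and $\sigma Z_0$ have a link.

Since the marginals are fixed, Lusin's theorem allows us to treat measurable functions of $x$ alone, or of $x'$ alone, as continuous when taking weak limits. If $\mu,\mu'$ are ergodic, almost all ergodic components of a link are links.

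**Lemma 3.** *For each $N$ in an unbounded set let $(x,x')$ be a coupling of $\mu$ and $\mu'$, and put $\Delta_n=\sum_{k=1}^n(f(T^kx)-f'(T'^kx'))$. Let $\lambda_N$ be the law of $(T^\tau x,T'^\tau x',\Delta_\tau)$, with $\tau$ independent and uniform on $\{1,\dots,N\}$. Then $\{\lambda_N\}$ has a weak limit point $\lambda$ on $\Omega\times\Omega'\times[-\infty,\infty]$. If $\lambda(|d|<\infty)=1$, then $\lambda$ is a link. If $\lambda(|d|<\infty)>0$ and $\mu,\mu'$ are ergodic, then $\lambda(\,\cdot\mid|d|<\infty)$ is a link.*

*Proof.* The first two marginals are fixed, so the sequence is tight. The image of $\lambda_N$ under $\widehat T$ is within $1/N$ of $\lambda_N$, so $\lambda$ is invariant. The event $\{|d|<\infty\}$ is invariant. Conditioning on it gives invariant marginals that are absolutely continuous with respect to $\mu$ and $\mu'$. In the ergodic case they equal $\mu$ and $\mu'$. ∎

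### 5.2. Proofs of Theorem 1 and Proposition 1

If (b) holds, the normalized block sums of $\{Z_k\}$ satisfy (4) with $q=r$ and $a=r/2$.

Assume (a). We may take $\sigma=1$ and, by Jensen's inequality, $q\le1$. Fix $0<b\le\min(a,1)/4$, and put $M_j=2^{\lfloor(1/2-b)j\rfloor}$. Let $N=2^J$, and let $U$ be uniform on $[0,M_J)$ and independent of the sequences in (4). For $0\le j\le J$ define the vector $O^j$ by
$$O_i^j=\lfloor(U+S_{i2^j})/M_j\rfloor,\qquad0\le i\le N2^{-j}.$$
Since $M_j$ divides $M_{j+1}$, the vector $O^{j+1}$ is a function of $O^j$. Define $\widetilde O^j$ in the same way from $W$. No constant below depends on $J$.

*Step 1: one scale.* Fix $j<J$, and put $L=2^j$ and $\gamma=L^{-b}M_j$. Use (4) with $n=L$, and let $G_i=\sqrt L(Z_1^{(L)}+\dots+Z_i^{(L)})$. With a further independent variable $U'$, uniform on $[0,1)$, set
$$K_i=\lfloor(S_{iL}-G_i)/\gamma+U'\rfloor+\chi_i.$$
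Here $\chi_i\in\{0,\pm1\}$ is chosen, equal to 0 when possible, so that
$$\lfloor(U+G_i+\gamma K_i)/M_j\rfloor=O_i^j.$$
Such a choice exists because $\gamma\le M_j$. We have $K_0=0$. Also $\chi_i=0$ unless $U+S_{iL}$ is within $\gamma$ of $M_j\mathbb Z$, an event of probability at most $2L^{-b}$. By (4) and (7),
$$E|K_i-K_{i-1}|^q\le CL^{2bq-a}+4L^{-b}\le CL^{-b}.$$

Apply Lemma 2 with $n=N/2L$, $M=M_{j+1}$, $Q_0=U$ and
$$\zeta_i=G_{2i}-G_{2i-1},\qquad X_i=G_{2i}-G_{2i-2},\qquad e_i=K_{2i}-K_{2i-2}.$$
The $V_i$ are i.i.d. and independent of $U$. Their Gaussian law $\nu$ satisfies $\|\nu_t-\nu\|\le t/\sqrt L$. So (8) and (9) hold with $\varepsilon=CL^{-b}$ and $R=CL^b$.

The rounded positions in the lemma are the $O_i^{j+1}$. Moreover $O_{2i}^j=\lfloor Q_i/M_j\rfloor$, and $O_{2i-1}^j=\lfloor(Q_i-\zeta_i)/M_j\rfloor$ unless $K_{2i}\neq K_{2i-1}$. We thus get a map $\Gamma_j$ and a vector $\omega^j$ of i.i.d. uniform variables, independent of $(U,O^{j+1})$, such that
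$$(O_{2i-1}^j,O_{2i}^j)=\Gamma_j(O_{i-1}^{j+1},O_i^{j+1},\omega_i^j)\tag{14}$$
fails for an expected proportion at most $C2^{-cj}$ of the indices $i$.

The map $\Gamma_j$ depends only on $j$ and $b$. A white noise also satisfies (a). Hence the same statement holds for $\widetilde O$, *with the same map*.

*Step 2: the descent.* Couple $O^J$ and $\widetilde O^J$ by using (4) with $n=N$ and a common $U$. By (7), they differ with probability at most $CN^{bq-a}$.

Suppose that $(U,O^{j+1},\widetilde O^{j+1})$ has been constructed. Draw one vector $\omega^j$, independent of everything so far. Draw $O^j$ from its conditional law given $(U,O^{j+1},\omega^j)$, as determined in Step 1. Draw $\widetilde O^j$ likewise, given $(U,\widetilde O^{j+1},\omega^j)$. Then $(U,O^j)$ and $(U,\widetilde O^j)$ have their correct laws. After level 0, draw the sequences $Y$ and $Z$ from their conditional laws given $(U,O^0)$ and $(U,\widetilde O^0)$.

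*Step 3: propagation of errors.* Call the time $i2^j$ *$j$-bad* if $O_i^j\ne\widetilde O_i^j$. Time 0 is never bad. Say that there is a *fault* of level $j$ at time $i2^{j+1}$ if (14) fails for one of the two processes.

Suppose that $(2i-1)2^j$ or $2i2^j$ is $j$-bad. Then either this fault occurs, or one of the times $(i-1)2^{j+1}$, $i2^{j+1}$ is $(j+1)$-bad. By downward induction, on the event $O^J=\widetilde O^J$ every $j$-bad time is within $2^{l+2}-2^{j+1}$ of a fault of some level $l\ge j$.

The expected number of faults of level $l$ is at most $CN2^{-l-cl}$. Let $t(n)=2^j\lfloor n2^{-j}\rfloor$. The expected proportion of $n\le N$ for which $t(n)$ is $j$-bad is therefore at most
$$CN^{bq-a}+C\sum_{l\ge j}2^{-cl}\le C2^{-cj}.$$
If $t(n)$ is not $j$-bad, then
$$|S_n-W(n)|\le M_j+|S_n-S_{t(n)}|+|W(n)-W(t(n))|.$$
By (4) with $n=1$ we have $E|Y_0|^q<\infty$. So the $q$th moment of the right side is at most $C2^j$, and
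$$\frac1N\sum_{n=1}^NP(|S_n-W(n)|>x)\le C2^{-cj}+C2^jx^{-q}.\tag{15}$$
For $j>J$ the bound (15) holds by Markov's inequality alone. Taking $2^j$ of order $x^{q/2}$, we bound the left side by $Cx^{-c}$ for all $x\ge1$, uniformly in $N$. Lemma 3 gives a link with $P(|D_0|>x)\le Cx^{-c}$. This proves (b). ∎

*Proof of Proposition 1.* We may assume $\sigma=1$, $N=2^J$ and $\varrho+\varepsilon<1/2$. Put $j_1=\lfloor(2\varrho+\varepsilon)J\rfloor$, and take $b$ so small that $M_{j_1}/N^\varrho\to\infty$. Start the descent at level $j_1$, from the given coupling and an independent $U$. Each grid point is $j_1$-bad with probability $o(1)$, uniformly. Thus (15) holds for each fixed $j$ with an additional term $o(1)$. This gives the second claim.

The joint law of $O^{j_1},\widetilde O^{j_1}$ is retained, so the maximal error on that grid is $O_P(M_{j_1})$. The maximal oscillation of $W$ between grid points is $O_P((2^{j_1}\log N)^{1/2})$. The original coupling shows that the same is true of $S$, and this is a property of the law of $S$ alone. The first claim follows. ∎

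### 5.3. Proofs of Proposition 2 and Theorem 2

At the cost of doubling the error, the $\eta_i$ may be taken to be independent copies of $S_n$. Indeed, replace each $\eta_i$ by a sample from the conditional law of the $i$th block sum given $\eta_i$, independently for different $i$. This remark applies in every $L^p$ norm.

*Proof of Proposition 2.* Make this replacement. Interpolation between $L^1$ and $L^p$ shows that (6) holds in the $L^2$ norm, with a smaller $a$. Put $\sigma_n=\|S_n\|_2/\sqrt n$. Let $\kappa>0$ be small, $N^{1-2\kappa}\le n\le N^{1-\kappa}$ and $k=\lfloor N/n\rfloor$. Then
$$\left\|\frac{S_N}{\sqrt N}-\frac{\eta_1+\dots+\eta_k}{\sqrt{kn}}\right\|_2\le C\sqrt k\,n^{-a}+N^{-\kappa/2+o(1)}\ll N^{-\kappa/3}.\tag{16}$$
In particular $|\sigma_N-\sigma_n|\ll N^{-\kappa/3}$. For large $N$, one value of $n$ serves all $N'\in[N,2N]$. Hence $\sigma_N$ converges to a limit $\sigma$, with error $O(N^{-\kappa/3})$.

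By Sakhanenko's inequality (see [4, Lemma 2]), a sum of independent centered variables $X_i$ can be coupled with a centered normal variable of the same variance at mean distance at most $C_p(\sum E|X_i|^p)^{1/p}$. For the normalized sum in (16), this bound is $k^{1/p-1/2}N^{o(1)}$. So $S_N/\sqrt N$ can be coupled with $\sigma Z_0$ at mean distance $O(N^{-c})$.

Finally use (6) for blocks of length $N$, and apply this coupling to each independent copy of $S_N$ separately. This gives (4) with $q=1$. ∎

*Proof of Theorem 2.* Choose $\vartheta<1$ with $A\vartheta>1/2$. Put $m=\lceil n^\vartheta\rceil$ and $u(n)=\|S_n\|_p$. The sums
$$\eta_i=\sum_{(i-1)n<k\le in-m}Y_k^{(m)}$$
are independent, and
$$\|S_{in}-S_{(i-1)n}-\eta_i\|_p\le u(m)+n\delta(m).\tag{17}$$
By the remark above and the Marcinkiewicz–Zygmund inequality,
$$u(kn)\le C_p\sqrt k\,u(n)+2k\bigl(u(m)+n\delta(m)\bigr).$$

Let $\rho=\limsup\log u(n)/\log n\le1$, and suppose that $\rho>1/2$. Given $N$, take $n=\lfloor N^{1/(1+\kappa)}\rfloor$ and $k=\lfloor N/n\rfloor$. Using $u(N)\le u(kn)+\max_{l<n}u(l)$, we get
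$$(1+\kappa)\rho\le\max\{\kappa/2+\rho,\ \kappa+\vartheta\rho,\ \kappa+1-A\vartheta\}.$$
This is false for small $\kappa>0$. Thus $u(n)\le n^{1/2+o(1)}$. Now (17) gives (6), and Proposition 2 applies. ∎

### 5.4. Proof of Theorem 3

*Sufficiency.* Let $w$ be a continuous, concave, increasing and unbounded function on $[0,\infty)$ with $w(0)=0$. Then $\sum_{n\le N}w(|s_n-s_n'|)$ is a metric on $\mathbb R^N$. By Kantorovich–Rubinstein duality [24], the minimum of $\sum_{n\le N}Ew(|S_n-W(n)|)$ over all couplings equals
$$\sup_F\ \bigl[EF(S_1,\dots,S_N)-EF(W(1),\dots,W(N))\bigr],\tag{18}$$
where $F$ is bounded and 1-Lipschitz for this metric. If (18) is $O(N)$, Lemma 3 gives the SIP with $Ew(|D_0|)<\infty$.

Replace the steps by normal ones, one at a time, starting with the last. The $k$th replacement contributes $E[g(Y_k)-g(Z)]$, where $Z$ is an independent standard normal variable and, for fixed $S_1,\dots,S_{k-1}$,
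$$g(x)=EF\bigl(S_1,\dots,S_{k-1},(S_{k-1}+x+B(l))_{0\le l\le N-k}\bigr).$$
The expectation is over a Wiener process $B$. For $j\ge0$ define $g_j$ in the same way, with $B(\max(l,4^j))$ in place of $B(l)$. Then $|g-g_0|\le w(1)$. Since $F$ is bounded, $\|g_j'\|_\infty\to0$.

The arguments of $F$ in $g_j$ and $g_{j+1}$ differ in at most $4^{j+1}$ coordinates. The differences are centered normal variables of variance at most $4^{j+1}$, independent of $B(4^j)$. Hence
$$g_j(x)-g_{j+1}(x)=Eh_j(x+B(4^j)),\qquad\|h_j\|_\infty\le8\cdot4^jw(2^j),$$
for some function $h_j$. Differentiating the normal density gives
$$\|(g_j-g_{j+1})^{(m)}\|_\infty\le C2^{(2-m)j}w(2^j),\qquad m=2,3,4.\tag{19}$$
The first two moments of $Y_k$ and $Z$ agree. Taylor's formula therefore yields
$$|E[g(Y_k)-g(Z)]|\le2w(1)+C\sum_{j\ge0}w(2^j)v_j,\qquad v_j=2^{-j}+EY_0^2\min(1,2^{-j}|Y_0|).$$

In case (i), $\sum v_j<\infty$. The series then converges for $w(x)=\sum_i\min(1,x/K_i)$, provided $K_i$ grows fast enough. In case (iii) it converges for $w(x)=x^r$.

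If $EY_0^3=0$ and $EY_0^4<\infty$, take $w(x)=x$ and expand one order further. By (19), the $j$th term is $O(2^{-j})$. This proves the sufficiency in (iv).

*Necessity in (iv).* Suppose that $E|D_0|<\infty$. The variables $D_n-D_0$ are uniformly integrable, so
$$Ee^{iS_n/\sqrt n}-e^{-1/2}=in^{-1/2}E\bigl[(D_n-D_0)e^{iW(n)/\sqrt n}\bigr]+o(n^{-1/2}).$$
Approximate $E(D_0\mid Z_k,k\in\mathbb Z)$ in $L^1$ by functions of finitely many $Z_k$. This shows that $E[D_0e^{iW(n)/\sqrt n}]\to e^{-1/2}ED_0$. By stationarity and the same argument for backward sums, the term with $D_n$ has the same limit. So the left side is $o(n^{-1/2})$. It also equals $-ie^{-1/2}EY_0^3/(6\sqrt n)+o(n^{-1/2})$. Hence $EY_0^3=0$.

*Proof of (ii).* By Lemma 3 the SIP holds. For $j\ge2$ put $L=4^j$, $m=j^4$, $R=j^42^j$ and
$$\psi_k=e^{i2^{-j}(S_{(k+1)L}-S_{kL})}-e^{i2^{-j}(W((k+1)L)-W(kL))},\qquad a_j=E\psi_0.$$
Let $\chi$ equal 1 on $[-R,R]$, vanish outside $[-2R,2R]$, and be linear in between.

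For $k\le m$ we have $E|D_{kL}-D_0|\le2\sqrt{mL}=2Rj^{-2}$. Also $\|m^{-1}\sum_{k=0}^{m-1}\psi_k-a_j\|_2\le2j^{-2}$, because $\{\psi_k\}$ is a difference of two i.i.d. sequences. By stationarity,
$$E\chi(D_0)\psi_0=\frac1m\sum_{k=0}^{m-1}E\chi(D_{kL})\psi_k=a_jE\chi(D_0)+O(j^{-2}).$$
We have $|\psi_0|\le\min(2,2^{-j}|D_L-D_0|)$, $P(|D_L-D_0|>R)\ll j^{-2}$ and $E\chi(D_0)\to1$. Consequently
$$|a_j|\ll E\bigl[\min(1,2^{-j}|D_0|);\ |D_0|\le3j^42^j\bigr]+j^{-2}.$$
For large $d$, there are $O(\log\log d)$ indices with $2^j<d\le3j^42^j$, and they satisfy $\log j\asymp\log\log d$. The indices with $2^j\ge d$ contribute a geometric series. Hence $\sum|a_j|/\log j<\infty$.

Let $\varphi$ be the characteristic function of $Y_0$. Since $\varphi(t)e^{t^2/2}=1+o(t^2)$, we have $|a_j|\asymp L|\varphi(2^{-j})-e^{-1/(2L)}|$ for large $j$. The function $\cos x-1+x^2/2$ is nonnegative, and it is at least $x^2/4$ for $|x|\ge3$. Taking real parts gives
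$$E[Y_0^2;\,|Y_0|>3\cdot2^j]\ll|a_j|+4^{-j}.$$
Divide by $\log j$ and sum over $j$. ∎

### 5.5. Proof of Theorem 4

We use two elementary facts. If $\xi_{k-m},\dots,\xi_{k+m}$ are $\mathcal A$-measurable, then
$$E|Y_k-E(Y_k\mid\mathcal A)|\le2\theta(m).\tag{20}$$
If $U$ is uniform on $[0,1)$ and independent of $(X,X',\mathcal A)$, then
$$E\|\mathcal L(X+\gamma U\mid\mathcal A)-\mathcal L(X'+\gamma U\mid\mathcal A)\|\le E\min(1,|X-X'|/\gamma).\tag{21}$$

For an interval $I$ of $b$ integers let $\mathcal T_I=\sigma(\xi_k,k\notin I)$ and
$$\Psi_I=\sum_{k\in I}Y_k+\sum_{k\notin I}\bigl(Y_k-E(Y_k\mid\mathcal T_I)\bigr).$$
By (20), the second sum is bounded in $L^1$, uniformly in $I$. The first step of the next proof is a tail argument of the kind used for zero–two laws [10].

**Lemma 4.** *Under Assumption 1, for every $\gamma>0$,*
$$E\|\mathcal L(\Psi_I+\gamma U\mid\mathcal T_I)-\mathcal N(0,\sigma^2b)\|\to0\qquad(b\to\infty).$$

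*Proof. Step 1.* We show that
$$\tau_b=E\|\mathcal L(\Psi_I+\gamma U\mid\mathcal T_I)-\mathcal L(\Psi_I+\gamma U+\gamma\mid\mathcal T_I)\|\to0.$$
Let $\mathcal K_I\subset L^\infty(\Omega\times\mathbb R)$ consist of the functions $0\le\phi(x,u)\le1$ that depend only on $(x_k)_{k\notin I}$ and $u+\Psi_I(x)$. These sets are weak* compact. They decrease as $I$ grows, because $\Psi_J-\Psi_I$ is $\mathcal T_I$-measurable for $I\subset J$. With $F_\phi(x,u)=E\phi(x,u+\gamma U)$ we have
$$\tau_b=\max_{\phi\in\mathcal K_I}E[F_\phi(\xi,0)-F_\phi(\xi,\gamma)].$$
By compactness, $\lim\tau_b=E[F(\xi,0)-F(\xi,\gamma)]$, where $F=F_\phi$ for some $\phi$ lying in every $\mathcal K_I$. The function $F$ is Lipschitz in $u$, with constant $1/\gamma$.

Take $\xi^*$ and $\Psi=\Psi^{(r)}$ as in (D). The sequences $T^n\xi$ and $T^n\xi^*$ have law $\mu$ and agree outside a finite interval $I$. Their values of $\Psi_I$ differ by $\Psi$. Hence
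$$F(T^n\xi,u)=F(T^n\xi^*,u+\Psi)\quad\text{a.s.}$$
Let $n\to\infty$. Approximation by functions of finitely many coordinates shows that $F(T^n\xi^*,v)-F(T^n\xi,v)\to0$ in probability. By the Lipschitz property this holds locally uniformly in $v$. Since $T$ is mixing, $T^n\xi$ is asymptotically independent of $\Psi$. Discretizing $\Psi$, we conclude that
$$\int E|F(\xi,u)-F(\xi,u+t)|\,P(\Psi\in dt)=0\quad\text{for all }u.$$
The numbers $t$ for which the integrand vanishes for all $u$ form a closed group. It contains the support of every $\Psi^{(r)}$, so by (D) it is $\mathbb R$. Thus $\tau_b\to0$.

*Step 2.* Fix integers $K,m$. Let $I'$ be $I$ with $m$ points removed at each end, and let $X=E(\sum_{k\in I'}Y_k\mid\xi_l,l\in I')$. By (20), $X$ is within a constant $C_m$ in $L^1$ of both $\Psi_I$ and $\sum_{k\in I}Y_k$. We change the law in the lemma in four steps.

1. Replacing $\gamma U$ by $K\gamma U$ costs at most $K\tau_b$, since the law of $K\gamma U$ is the average of the laws of $\gamma U+j\gamma$, $0\le j<K$.
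2. Replacing $\Psi_I$ by $X$ costs at most $C_m/(K\gamma)$, by (21).
3. Dropping the conditioning costs at most $3\beta(m)$.
4. By (C) and (21), replacing $X$ by $\sigma W(b)$ costs at most $C_m/(K\gamma)+2E\min(1,|D_0|/(K\gamma))$.

The resulting law is within $K\gamma/(\sigma\sqrt b)$ of $\mathcal N(0,\sigma^2b)$. Let $b$, then $K$, then $m$ tend to infinity. ∎

**Lemma 5.** *Let Assumption 1 hold, and let $0<\varepsilon<1/10$ and $K>0$. There is $\delta>0$ with the following property. If $\tilde f$ is a function on $\Omega$ with $E|f-\tilde f|<\delta$, and $f,\tilde f$ have a link with $P(|d|>K)\le\varepsilon$, then they have an ergodic link with*
$$P(x_0=\tilde x_0,\ |d|\le4\varepsilon)\ge1-10\varepsilon.\tag{22}$$

*Proof.* Let $B=\lceil3/\varepsilon\rceil$. For large $b$ put $\ell=Bb$, $m=\lfloor b^{1/4}\rfloor$, $I=(m,m+b]$ and $J=(m+b,\ell+m]$. Let $U_1,U_2,\dots$ be independent uniform variables on $[0,1)$, and let $U_0=0$. Define
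$$\zeta_i=(\xi_{k+(i-1)\ell})_{k\in J},\qquad\widehat X_i=E(S_{i\ell}-S_{(i-1)\ell}\mid\xi_k,k\le i\ell+m),$$
and $X_i=\widehat X_i+\varepsilon(U_i-U_{i-1})$. Put $\psi=E(S_\ell-S_{m+b}\mid\zeta_1)$. Let $\nu$ be the law of $(\zeta_1,\psi+\sigma\sqrt b\,Z)$, with $Z$ an independent standard normal variable.

*Step 1: verification of* (8). The variable $\Theta=\sum_{k\in[1,\ell]\setminus I}E(Y_k\mid\mathcal T_I)$ is $\mathcal T_I$-measurable. By (20), as $b\to\infty$,
$$\|\widehat X_1-S_\ell\|_1\to0,\qquad\|S_\ell-\Psi_I-\Theta\|_1\to0,\qquad\|\Theta-\psi\|_1=O(m)=o(\sqrt b).$$
Lemma 4 and (21) give
$$E\|\mathcal L(\widehat X_1+\varepsilon U_1\mid\mathcal T_I)-\mathcal N(\psi,\sigma^2b)\|\to0.$$
A translation by at most $\varepsilon$ changes this normal law by $o(1)$. Conditioning on $\{\xi_k,k\le m\}$ changes the law of $\zeta_1$ by at most $\beta(b)$ on average.

Put $V_i=(\zeta_i,X_i)$. Then $V_1,\dots,V_{i-1}$ are functions of $U_1,\dots,U_{i-1}$ and $\{\xi_k,k\le(i-1)\ell+m\}$. By stationarity,
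$$\sup_iE\|\mathcal L(V_i\mid V_1,\dots,V_{i-1})-\nu\|\to0.$$
Let $M=\eta\sigma\sqrt b$, with $\eta>0$ to be chosen. Then $\|\nu_t-\nu\|\le\eta$ for $0\le t\le M$.

*Step 2: verification of* (9). Let $\widetilde S_n$ be the partial sums of $\tilde f$. Take further independent variables $U'$ and $Q_0$, uniform on $[0,1)$ and $[0,M)$. Let $\tilde e_i$ be the increments of the sequence
$$\bigl\lfloor(\widetilde S_{i\ell}-\widehat X_1-\dots-\widehat X_i)/\varepsilon+U'\bigr\rfloor.$$
The positions $\widetilde Q_i$ of Lemma 2, formed with $\gamma=\varepsilon$, satisfy
$$-\varepsilon<\widetilde Q_i-Q_0-\widetilde S_{i\ell}<2\varepsilon.\tag{23}$$
By (7), $E|\tilde e_i|\le(\ell\delta+o(1))/\varepsilon$. If $\ell\delta\le1$, the second part of (9) holds with $q=1$ and $R=C\sqrt B/\eta$. The same construction for $f$ gives positions $Q_i$ with the same properties.

Choose $\eta$ so that the bound (10), with $\eta$ in place of $\varepsilon$, is at most $\varepsilon$. Then choose $b$ large and finally $\delta$ small, so that (8) and (9) hold with $\eta$ in place of $\varepsilon$, and
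$$(2K+1)/M\le\varepsilon,\qquad8\sum_{r\ge m}\theta(r)+\ell\delta\le\varepsilon^2.\tag{24}$$
For any number $n$ of blocks, Lemma 2 now applies to both $f$ and $\tilde f$, with the same $\Gamma$.

*Step 3: recoupling.* Take $(x,\tilde x)$ from the given link. Form the rounded positions $O$ from $(x,f)$ and $\widetilde O$ from $(\tilde x,\tilde f)$, using a common $Q_0$. By (7), (23) and (24), $P(O_i\ne\widetilde O_i)\le3\varepsilon$.

Keep only the joint law of $(Q_0,O,\widetilde O)$, and adjoin one independent vector $\omega$. Redraw each sequence, with its auxiliary variables, from its conditional law given $Q_0$, its own rounded positions and $\omega$. This is a new coupling of $\mu$ with itself. By (10), the event
$$(\zeta_i,Q_i)=(\tilde\zeta_i,\widetilde Q_i)$$
has probability at least $1-8\varepsilon$, on average over $i$.

Put $\Delta_k=S_k(x)-\widetilde S_k(\tilde x)$. On this event (23) gives $|\Delta_{i\ell}|\le3\varepsilon$. Consider the times $k$ with $(i-1)\ell+b+2m<k\le i\ell$, which form a proportion at least $1-\varepsilon$ of all times. On the same event we have $x_k=\tilde x_k$ at these times.

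Compare each term of $\Delta_{i\ell}-\Delta_k$ with the corresponding $E(Y_l\mid\zeta_i)$, which on this event is the same for both sequences. By (20) and (24), $|\Delta_{i\ell}-\Delta_k|$ is bounded there by a variable of mean at most $\varepsilon^2$. Markov's inequality now gives
$$\frac1{n\ell}\sum_{k\le n\ell}P(x_k=\tilde x_k,\ |\Delta_k|\le4\varepsilon)\ge1-10\varepsilon.$$
The event in (22) is closed. Letting $n\to\infty$ in Lemma 3, we obtain a link satisfying (22). Some ergodic component of it also satisfies (22). ∎

*Proof of Theorem 4.* Entropy is an isomorphism invariant. If (5) holds, then $S_n-S_n'\circ\Phi$ is tight, and (C) gives $\sigma=\sigma'$.

For the converse we use two known results. First, the shift of an absolutely regular sequence is isomorphic to a Bernoulli shift, since it is an increasing limit of weak Bernoulli factors [18]. Second, by the theorem of Burton and Rothstein ([7], [22, Chapter 7]), for two Bernoulli shifts of equal finite entropy the joinings carried by graphs of isomorphisms are weakly dense among the ergodic joinings.

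The second result extends to infinite entropy. Write both shifts as countable products of two-symbol shifts. Apply the finite entropy result to the first $k$ factors, identify the remaining factors, and let $k\to\infty$.

Let $\mathcal E$ be the set of ergodic links of $f$ and $f'$, with the weak topology. It is not empty. To see this, take the two decompositions (2) conditionally independent over a common white noise. Adjoin $\xi,\xi'$ by their conditional laws given $Y,Y'$. Put $d=D_0-D_0'$ and pass to an ergodic component.

The links form a closed set of probability measures. A link $\lambda$ is ergodic exactly when
$$\inf_n\int\Bigl|\frac1n\sum_{k=0}^{n-1}\phi\circ\widehat T^k-\int\phi\,d\lambda\Bigr|\,d\lambda=0$$
for all $\phi$ in a suitable countable family of bounded continuous functions. So $\mathcal E$ is a $G_\delta$ set in a Polish space, and Baire's theorem applies to it.

Let $\mathcal U_n$ be the set of $\lambda\in\mathcal E$ such that $\int|x_0-h(x')|\,d\lambda<1/n$ for some measurable $h:\Omega'\to[0,1]$. This set is open. We prove that it is dense.

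Fix $\lambda\in\mathcal E$, and let $\bar\lambda$ be its projection on $\Omega\times\Omega'$. The difference between $d$ and its smallest conditional median given $(x,x')$ is invariant, hence constant. So $d=D(x,x')$ for a measurable $D$, and
$$f(x)-f'(x')=\nabla D(x,x'),\qquad\text{where }\nabla D=D-D\circ(T\times T')^{-1}.$$
Given $\varepsilon$, choose $K$ with $\bar\lambda(|D|\ge K/2)<\varepsilon/2$, and take $\delta$ from Lemma 5.

Let $D^t=\max(-t,\min(D,t))$. Then $|\nabla D^t|\le|\nabla D|$, so $\nabla D^t\to\nabla D$ in $L^1(\bar\lambda)$. Hence there are bounded continuous functions $G$, arbitrarily close to $D$ in probability, with
$$\int|f(x)-f'(x')-\nabla G|\,d\bar\lambda<\delta.$$
Choose such a $G$, and then an isomorphism $\Phi$ whose graph joining is close to $\bar\lambda$. Put
$$g(x)=G(x,\Phi x),\qquad\tilde f=f'\circ\Phi+g-g\circ T^{-1}.$$
We can arrange that $E|f-\tilde f|<\delta$, that $\mu(|g|\ge K/2)<\varepsilon/2$, and that the law of $(x,\Phi x,g(x))$ is within $\varepsilon$ of $\lambda$ in the Prokhorov metric.

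Under $\lambda$, the law of $(x,\Phi^{-1}x',d-g(\Phi^{-1}x'))$ is a link of $f$ and $\tilde f$ satisfying the hypothesis of Lemma 5. Let $(x,\tilde x,d)$ be distributed according to the ergodic link given by that lemma. Then the law $\lambda_\varepsilon$ of
$$(x,\ \Phi\tilde x,\ d+g(\tilde x))$$
belongs to $\mathcal E$. By (22) and stationarity, the distance of this triple from $(\tilde x,\Phi\tilde x,g(\tilde x))$ tends to 0 in probability as $\varepsilon\to0$. Hence $\lambda_\varepsilon\to\lambda$. Taking $h(x')=(\Phi^{-1}x')_0$ shows that $\lambda_\varepsilon\in\mathcal U_n$ when $10\varepsilon<1/n$. Thus $\mathcal U_n$ is dense.

The same holds with the two systems interchanged. By Baire's theorem there is an ergodic link under which $x_0$ is a function of $x'$ and $x_0'$ is a function of $x$. By invariance, its projection is carried by the graph of an isomorphism $\Phi$. As above $d=D(x,x')$, and $g(x)=D(x,\Phi x)$ satisfies (5). ∎
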